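\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem*{problem}{Van Strien's Problem}
\newtheorem*{question}{Question}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Int}{\operatorname{Int}}

\begin{document}

\title[Wild attractors in the H\'enon family]{Van Strien's problem and existence of wild attractors in the H\'enon family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the H\'enon family contains diffeomorphisms with a wild Cantor attractor, that is, a minimal Cantor set whose basin has positive Lebesgue measure but is meagre. This answers a question of van Strien, and contrasts with Lyubich's theorem that the quadratic family has no such attractor. More precisely, for parameters arbitrarily close to $(2,0)$, a Cantor set attracts an arbitrarily large proportion of a trapping rectangle, while an open and dense subset of the same rectangle is attracted to infinitely many sinks. The construction uses no perturbation other than changes of the two parameters.
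\end{abstract}

\maketitle

\section{Introduction}

\subsection{Wandering domains and wild attractors}
Let $f$ be a smooth map of a manifold. The \emph{basin} of a compact invariant set is the set of points whose forward orbits converge to it. A minimal Cantor set is a \emph{wild Cantor attractor} if its basin has positive Lebesgue measure and is meagre. Such a set is observed from a randomly chosen initial point with positive probability, but not from a topologically generic one.

Milnor \cite{M85} raised the problem of whether this can happen for unimodal maps. It can if the critical point has high order \cite{BKNS96}. Lyubich \cite{L94} proved that it cannot in the quadratic family. Together with the absence of wandering intervals \cite{G79}, this is one of the basic facts about quadratic maps. Van Strien \cite{vS10} asked whether the two facts remain true for the H\'enon family
\begin{equation}\label{henon}
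f_{a,b}(x,y)=(1-ax^2+y,\ bx),\qquad b\neq0 .
\end{equation}
This paper is about the question on attractors.

\begin{problem}
Does there exist a H\'enon map with a wild Cantor attractor?
\end{problem}

Homoclinic tangencies are known to produce sets of positive measure with behavior impossible for quadratic maps. Developing a model of Colli and Vargas \cite{CV01}, Kiriki and Soma \cite{KS17} showed that wandering domains with historic behavior are dense in dissipative Newhouse domains. Their result applies to $C^r$ perturbations of H\'enon maps, but it uses bump functions and so leaves the family \eqref{henon}. Berger and Biebler \cite{BB23} obtained such domains with five parameters, and for polynomial automorphisms of degree six.

Inside the family \eqref{henon}, the best understood Cantor attractors are those of period doubling type \cite{GvST89,CLM05}. They attract a whole trapping region except for the stable manifolds of countably many periodic orbits \cite{LM11}, so they are not wild. Benedicks, Martens and Palmisano \cite{BMP} showed that such an attractor can coexist with infinitely many sinks, but it still has a trapping region of its own. Basins of positive measure with empty interior are known for maps with an invariant submanifold \cite{AYYK92} and for certain $C^1$ diffeomorphisms \cite{GGS22}.

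\subsection{Main results}
We answer the problem affirmatively.

\begin{maintheorem}\label{main}
For every $\eta>0$ there is $b_\eta>0$ with the following property. Every open interval in $(-b_\eta,b_\eta)$ contains some $b\ne0$ such that, for some $a\in(2-\eta,2+\eta)$, the map $f_{a,b}$ sends a rectangle $B$ into its interior and
\begin{enumerate}[\rm(1)]
\item there is a minimal Cantor set $A\subset B$ whose basin meets $B$ in a set of measure at least $(1-\eta)\operatorname{Leb}(B)$;
\item there are infinitely many sinks in $B$, and the union of their basins is dense in $B$.
\end{enumerate}
In particular, the basin of $A$ is nowhere dense in $\mathbb R^2$, and for $\eta<1$ the set $A$ is a wild Cantor attractor.
\end{maintheorem}

Three comments are in order.
\begin{itemize}
\item (Type of the attractor) The dynamics on $A$ is an adding machine, and $A$ is Lyapunov stable. Generic orbits miss it because they are caught by sinks. In \cite{BKNS96}, on the other hand, the wild attractor lies inside a larger transitive attractor.
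\item (Wandering domains) By (2), every open subset of $B$ meets the basin of a sink. So the positive measure in (1) does not come from a wandering domain. We do not treat van Strien's question on wandering domains.
\item (Parameters) Both $a$ and $b$ are adjusted infinitely many times. We make no claim for a prescribed value of $b$.
\end{itemize}

An adding machine is uniquely ergodic, so we also obtain the following.

\begin{maincorollary}\label{cor}
Arbitrarily close to $(2,0)$ there are parameters for which $f_{a,b}$ has a non-atomic physical measure with nowhere dense basin.
\end{maincorollary}

Our method does not decide the following.

\begin{question}
Can a wild Cantor attractor of a H\'enon map be contained in a transitive topological attractor?
\end{question}

\section{Outline of the proof}

\subsection{Nested renormalizations}
The set $A$ is the intersection of nested periodic boxes. The return map $F_k$ to the box of level $k$ is close to a quadratic map, and its Jacobian has modulus about $|J_k|=|b|^{P_k}$, where $P_k$ is the period. We use the classical rescaling near Misiurewicz parameters \cite{DH85,PT93} and the coordinates of \cite{CLM05}. In Section \ref{s.dist} we show that the measure lost in passing from level $k$ to level $k+1$ is at most a power of $|J_k|$. This gives Theorem \ref{main}\,(1).

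\subsection{A second critical point}
An orbit can reach the fold of $F_k$ from two sides, and the two critical values differ by about $|J_k|$. At infinitely many levels we put one of them just inside the next box and the other just outside. We then close the outer one up into a sink, as in \cite{N79}. This costs one parameter, and $b$ supplies it: however short the remaining interval of $b$ is, $b^{P_k}$ varies over it by a huge factor when $k$ is large. Folds with different pasts were exploited in \cite{B18}, and the dependence of deep renormalizations on $b$ in \cite{LM11}.

The sink of an outer critical value has a basin of width about $|J_k|^2$ near that value. In general the outer critical values, which still depend on the more distant past, are spread over the same width. We choose a combinatorial type in which the past is unique for one more step. The spread is then $|J_k|^3$, and one sink absorbs all of them. The remaining dynamics has a dominated splitting. This is done in Section \ref{s.sink}.

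\subsection{Reaching every open set}
A small open set may shrink each time it passes a fold, which is the mechanism of \cite{CV01,KS17}. Ou \cite{Ou20} excluded this for period doubling. In Section \ref{s.growth} we exclude it, by a different argument, along stretches of levels whose periods at least double. Any given open set is therefore spread across some deep box, where it meets the basin of the next sink. Section \ref{s.proof} treats a countable basis of open sets in this way.

\section{Preliminaries}

\subsection{H\'enon-like families}
The map $(x,y)\mapsto(-ax,-ay/b)$ conjugates $f_{a,b}$ to
$$H(x,y)=(x^2+c+by,\ x),\qquad c=-a .$$
We work with $H$. Let $\D(z,r)$ be the complex disc of center $z$ and radius $r$, and put $\D(r)=\D(0,r)$ and $\Delta=\D(-2,1)$.

A \emph{$\delta$-family with coupling $J\in\mathbb R\setminus\{0\}$} is a family $F_c(x,y)=(g_c(x,y),x)$, where $g$ is holomorphic on $\Delta\times\D(4)^2$, is real for real arguments, and satisfies
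$$|g_c(x,y)-x^2-c|\le\delta,\qquad |\partial_yg_c/J-1|\le\delta .$$
For small $b$, $H$ is such a family with $J=b$. We write an orbit as a sequence $(x_t)$, the \emph{state} at time $t$ being $(x_t,x_{t-1})$.

Put $p=g_c(\cdot,0)$. Let $\omega$ be its critical point near $0$, let $v=p(\omega)$, and let $q_\pm$ be its inverse branches close to $\pm\sqrt{x-c}$. Let $\beta$ be its positive fixed point, and put $\beta^-=q_-(\beta)$ and $\sigma=p'(\beta)$.

Throughout, $\delta$ is a small absolute constant, and all periods $m$ are at least a large absolute constant $m_*$ chosen after $\delta$. Unless stated otherwise, the constants in $O(\cdot)$ and $\asymp$ are absolute, and $o(1)$ refers to $m\to\infty$.

\subsection{Windows}
We use two types of inverse branches of $p^{m-1}$.
\begin{description}
\item[Type I] $c$ is close to $-2$ and $Q_m=q_-\circ q_+^{m-2}$. Here $q_+$ contracts $\D(1,2.5)$ into itself.
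\item[Type II] $c$ is close to the parameter $-1.89291\ldots$ at which $x^2+c$ has the critical orbit
$$0\mapsto-1.893\mapsto1.690\mapsto0.964\mapsto-0.964\quad(\text{a fixed point}),$$
and $Q_m=q_-\circ q_+^2\circ q_-^{m-4}$. Here $q_-$ contracts a complex neighborhood of $[-1.52,0.4]$ into itself.
\end{description}
In both cases $Q_m$ is univalent with uniformly bounded distortion, and it converges exponentially to a constant $Q_\infty(c)$. For $x^2+c$, the function $v-Q_\infty$ vanishes at the indicated parameter. Its derivative there is $\sum_{j\ge0}1/(p^j)'(v)$, which equals $2/3$ for type I and $0.63\ldots$ for type II. By Rouch\'e's theorem, $v-Q_m(\omega)$ has a unique zero $c_m$ nearby. It is real, and the derivative $\tau$ at $c_m$ satisfies $\tau\asymp1$.

At $c=c_m$ put $\rho=Q_m'(\omega)$, $\kappa=p''(\omega)/2$, $\lambda=\rho/\kappa$ and $\ell=|\lambda|$. Then $\ell\geq10^{-m}$, and $\ell$ is exponentially small in $m$. We rescale by
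$$c=c_m+\frac{\rho^2}{\kappa\tau}\,\tilde c,\qquad x=\omega(c)+\lambda X,$$
and call the set $\{\tilde c\in\Delta\}$ the \emph{window} of the given type and period. In the window,
$$p(\omega+\lambda X)-Q_m(\omega)=\rho^2\kappa^{-1}(X^2+\tilde c)+O(\ell^3),$$
and $Q_m'=\rho(1+o(1))$ within distance $O(\ell)$ of $\omega$. Hence for any fixed $R\ge25$ and $|X|\le R$, the map $\tilde p(X)=(p^m(\omega+\lambda X)-\omega)/\lambda$ satisfies
\begin{equation}\label{1d}
\tilde p(X)=X^2+\tilde c+o(1),\qquad \tilde p'(X)=2X(1+o(1)).
\end{equation}
For type I, bounded distortion on $[-1.2,\beta]$ gives
\begin{equation}\label{Qn}
|Q_n'(x)|\asymp Q_n(x)-\beta^-\asymp\sigma^{-n}\qquad(n\ge2,\ x\in[-1.2,1.2]).
\end{equation}
In particular $d:=v-\beta^-\asymp\ell\asymp\sigma^{-m}$ for real parameters in the window, and windows of type I with different periods are disjoint.

\subsection{Renormalization}
A \emph{word} is a finite or infinite sequence of types and periods $m_1,m_2,\dots$. Put $F_1=H$, $P_k=m_1\cdots m_{k-1}$ and $J_k=-(-b)^{P_k}$. We always assume
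\begin{equation}\label{small}
|J_k|\le10^{-100m_k}.
\end{equation}
The next lemma defines the families $F_k$ inductively. We call $k$ the \emph{level}. When it is fixed we drop the index, and mark objects of level $k+1$ by a tilde.

\begin{lemma}[Renormalization Lemma]\label{ren}
In the window of $F=F_k$ there are a real holomorphic embedding $\Phi=\Phi_k:\D(R)^2\to\D(3)^2$ and a family $F_{k+1}(X,Y)=(G(X,Y),X)$ with the following properties.
\begin{enumerate}[\rm(1)]
\item $F^m\circ\Phi=\Phi\circ F_{k+1}$ on $\D(4)^2$, and $F_{k+1}$ is an $o(1)$-family with coupling $J_{k+1}$.
\item If $x_0=\omega+\lambda X$ with $|X|<4$, and $|x_{-1}|\le3$, then $F(x_0,x_{-1})=\Phi(X^+,X)$, where
$$X^+=\tilde p(X)+O(|J|^{0.9}).$$
For real data, $\partial X^+/\partial x_{-1}$ has the sign of $J$ and modulus $\asymp|J|/\ell^2$. Moreover $G(X,Y)$ is the value of $X^+$ at some $x_{-1}$, which for type II is $q_-(x_0)+O(J)$.
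\item The diameters of the sets $F^t(\Phi(\D(4)^2))$, $0\le t<m$, have sum $O(\ell)$.
\end{enumerate}
\end{lemma}

\begin{proof}
During $2m$ steps, an orbit of $F$ and the orbit of $p$ with the same initial $x$ differ by at most $10^{3m}|J|$, as long as the latter stays in $\D(3)$. By \eqref{small} this is $O(|J|^{0.9})$ even after division by $\ell^3$. Cauchy's inequality gives the same bound for derivatives.

So, for $x_0=\omega+\lambda Y$, the map $x_1\mapsto x_m$ is a small perturbation of $Q_m^{-1}$. Let $\xi(X,Y)$ be the value of $x_1$ for which $x_m=\omega+\lambda X$, and put $\Phi(X,Y)=(\xi(X,Y),\omega+\lambda Y)$. Then (2) holds with $X^+=(x_m-\omega)/\lambda$, because $\partial X^+/\partial x_1=\kappa\rho^{-2}(1+o(1))$. Applying (2) to the state $(x_m,x_{m-1})$ defines $G$ and gives the conjugacy. Assertion (3) follows from the contraction of the inverse branches.

It remains to estimate
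$$\partial_YG=-(\det DF^m)\circ\Phi\cdot\frac{\det D\Phi}{(\det D\Phi)\circ F_{k+1}} .$$
By (3) and the bounded distortion of $Q_m$, the logarithm of this function has oscillation $o(1)$ on $\D(4)^2$. The fixed point of $F_{k+1}$ near $(\tilde\beta,\tilde\beta)$ corresponds to a periodic orbit of $H$. So its value there is exactly $-(-b)^{P_{k+1}}=J_{k+1}$.
\end{proof}

For fixed $b$, the real windows of a word are nested intervals of the $c$-axis. They depend continuously on $b$, and their lengths tend to zero. Thus an infinite word satisfying \eqref{small} over an interval of $b$ determines a continuous curve $c=c(b)$. Any neighborhood of a point of the curve contains the window of a truncation of the word over a shorter interval of $b$.

\subsection{Boxes and tails}
From now on parameters are real and lie in the windows of all levels under consideration, including the next one. In particular $\tilde c\in[-2.01,-1.88]$. Put
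$$I=[\beta^-+d/2,\ \beta-d/2]\ \text{ for type I},\qquad I=[-1.9,\ 1.72]\ \text{ for type II},$$
and $B=B_k=I\times[-3,3]$. Then
$$I\supset[v-10^{-m},v+3],\qquad F(B)\subset\Int B,\qquad\Phi(B_{k+1})\subset B_k .$$
An orbit of $H$ \emph{enters level $k$} if it meets $\Phi_1\circ\dots\circ\Phi_{k-1}(B_k)$.

The \emph{hole} of level $k$ is the part of $B_k$ where $|X|\le1$. The point $(X^+,X)$ of Lemma \ref{ren}\,(2) is called the \emph{arrival}. Level $k$ is \emph{tame} if it is of type I, $|J_k|\le10^{-300m_k}$ and $m_{k+1}\le3m_k$.

\begin{lemma}\label{arr}
The arrival of a state in $B_k$ with $|X|\le1.5$ lies in $\Int B_{k+1}$ if $|X|\ge|J_k|^{1/4}$ or if level $k$ is tame.
\end{lemma}

\begin{proof}
By \eqref{1d} and Lemma \ref{ren}, $X^+-\tilde v=X^2(1+o(1))+O(|J|^{0.9})$. In the first case this is positive. In the second case the error term is smaller than $10^{-m_{k+1}}$.
\end{proof}

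A word has a \emph{tail} from level $j$ if $|J_j|\le10^{-300m_j}$ and, for all $k\ge j$, level $k$ is of type I and $m_{k+1}\in\{2m_k,2m_k+1\}$. All levels of a tail are tame.

\section{Bounded distortions}\label{s.dist}

\subsection{Expansion outside the hole}
Fix a level and write $X_t=(x_t-\omega)/\lambda$. A vector at $(x_t,x_{t-1})$ is \emph{horizontal} if its slope $|dx_{t-1}/dx_t|$ is at most $|J|^{-1/4}$. A \emph{horizontal curve} is a $C^1$ graph over $I$, contained in $B$, with horizontal tangents. If $|X_t|\ge0.6$, then along a horizontal vector
\begin{equation}\label{ric}
\frac{dx_{t+1}}{dx_t}=\partial_xg+\partial_yg\,\frac{dx_{t-1}}{dx_t}=p'(x_t)\bigl(1+O(|J|^{1/2})\bigr).
\end{equation}
This has modulus at least $\ell$, so the image vector is again horizontal.

\begin{lemma}\label{exp}
Suppose the level is of type I, and let $U=[-1.1,1.1]$. Every orbit in $B$ visits $U$ at least once in any $2m$ steps. If $x_0\in U$, $|X_0|\ge0.6$ and $n$ is the first return time to $U$, then $|(p^n)'(x_0)|\ge1.15$. If $|X_0|\ge1$, then $|(p^n)'(x_0)|\ge1.5$.
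\end{lemma}

\begin{proof}
Outside $U$ we have $p>-0.8$, and on $[1.1,\beta]$ the map $p$ at least triples the distance to $\beta$. Points of $I$ are at distance at least $d/2\asymp\sigma^{-m}$ from $\beta$ and $\beta^-$. This gives the first assertion.

It also shows that, for $n\ge2$, the signs of $x_1,\dots,x_{n-1}$ are $-,+,\dots,+$. Hence $p(x_0)=Q_n(p^n(x_0))$. With $u=|x_0-\omega|$, \eqref{Qn} gives
$$|(p^n)'(x_0)|\asymp\frac{u}{d+u^2}.$$
So there are absolute constants $R$ and $u_0$ such that this derivative is at least $2$ for $R\ell\le u\le u_0$. We use this $R$ in \eqref{1d}.

If $u\le R\ell$, then $n=m$ and \eqref{1d} applies. If $u\ge u_0$, then $n$ is bounded, and $p^n$ is close to the $n$-th iterate of $x^2-2$. The derivative of that iterate has modulus $2^n\sqrt{(4-x_n^2)/(4-x_0^2)}>1.6$.
\end{proof}

\begin{lemma}\label{sum}
Consider horizontal vectors along orbit segments in $B$ with $|X_t|\ge0.6$ for $0\le t<T$. Then $|dx_T/dx_0|$ grows uniformly exponentially in $T$. If $|X_T|\le1$, then
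\begin{equation}\label{E}
\sum_{t<T}\frac{\ell}{|x_t-\omega|\,|dx_T/dx_t|}\le K .
\end{equation}
For type I, $K$ is absolute. For type II, the statement holds with $K=K(m)$, provided that $F$ is a $\delta'$-family, the next level is of type I, and $\delta'$, $|J|$ and $1/m_{k+1}$ are small in terms of $m$.
\end{lemma}

\begin{proof}
For type I, cut the orbit at its visits to $U$. By \eqref{ric} and Lemma \ref{exp}, the derivative between consecutive visits is at least $1.1$. Each step outside $U$ expands by at least $2$. Summing geometric series gives both assertions.

For type II, let $c_0=c_0(m)$ be the parameter in the window of $x^2+c$ for which $\tilde v=\tilde\beta^-$. The critical orbit of $x^2+c_0$ is strictly preperiodic. By Misiurewicz's theorem \cite{Mi81}, the derivative then grows uniformly exponentially along bounded orbit segments avoiding a given neighborhood of $0$. This is a finite-time, open condition. Under our assumptions $g$ is as close to $x^2+c_0$ as we like, so it persists.
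\end{proof}

\subsection{Entry into the hole}

\begin{lemma}[Entry Lemma]\label{entry}
Under the assumptions of Lemma \ref{sum}, parametrize a horizontal curve by $x\in I$. The orbit of almost every $x$ enters the hole. There is a countable family of pairs $(W,T)$, with $W\subset I$ an interval, such that
\begin{enumerate}[\rm(1)]
\item every $x$ whose orbit first enters the hole at time $T$ belongs to some $W$ paired with $T$;
\item $X_T$ maps $W$ diffeomorphically into $[-1,1]$, and the tangent vectors at time $T$ are horizontal;
\item $\sum\sup_W|dX_T/dx|^{-1}\le K_k$.
\end{enumerate}
The constant $K_k$ is absolute for type I and depends only on $m$ for type II.
\end{lemma}

\begin{proof}
For each $T$, let $W$ run over those components of
$$\{x\in I\,;\ |X_t|>0.6\ \text{for }t<T,\ |X_T|\le1\}$$
which contain a point with $|X_t|>1$ for all $t<T$. Then (1) and (2) are clear from \eqref{ric}.

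Integrating \eqref{E} along $W$ gives $\sum_{t<T}\int_W|dx_t|/|x_t-\omega|\le2K$. This bounds the variation of $\sum_t\log|p'(x_t)|$ on $W$. To handle the corrections in \eqref{ric}, let $r_t=dx_{t+1}/dx_t$, and let $\Delta$ denote here the difference between two points of $W$. Then $|\Delta r_0-\Delta p'(x_0)|\le|J|^{1/2}$, and for $t\ge1$
$$|\Delta r_t-\Delta p'(x_t)|\le|J|^{1/2}\bigl(|\Delta x_t|+|\Delta x_{t-1}|+|\Delta r_{t-1}|\bigr).$$
These errors have sum $O(K|J|^{1/2})$, while $|r_t|\ge\ell$. Thus $X_T$ has distortion bounded in terms of $K$ on $W$.

Suppose that $W$ contains no endpoint of $I$. We claim that $X_T(W)\supset[-0.3,0.3]$. This is clear if $X_T=\pm1$ at the two ends. Otherwise $|X_t|=0.6$ at one end, for some $t<T$. Then $X_t(W)$ contains $(0.6,1]$ or its mirror image. Since $\tilde c\in[-2.01,-1.88]$, Lemma \ref{ren}\,(2) shows that
\begin{itemize}
\item $X_{t+m}(W)\supset[\tilde c+0.37,\tilde c+0.99]$, which is not contained in $[-1,1]$;
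\item $X_{t+2m}(W)\supset[-0.9,0.3]$.
\end{itemize}
The definition of $W$ now forces $T=t+2m$, and the claim follows.

The sets $W\cap\{|X_T|\le0.3\}$ are pairwise disjoint, because on each of them $T$ is the first time with $|X_T|\le0.6$. Bounded distortion therefore gives (3) for these $W$. The intervals $W$ containing a given endpoint of $I$ correspond to distinct visits of its orbit to the hole. Their contribution is bounded by a geometric series, by Lemmas \ref{exp} and \ref{sum}.

Finally, let $x\in\Int I$ never enter the hole. In this paragraph constants may depend on the level. By uniform expansion, arbitrarily small intervals around $x$ are mapped with bounded distortion onto horizontal arcs of a definite length. Such an arc meets $\{|X|\le0.6\}$ within a bounded time, so a definite proportion of it enters the hole. Hence $x$ is not a density point of the set of non-entering points, and that set is null.
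\end{proof}

\begin{proposition}\label{measure}
Consider the parameter given by an infinite word. Suppose that Lemma \ref{entry} holds at each level with $K_k\le|J_k|^{-1/100}$. Then, on every horizontal line in $B_1$, the points that fail to enter all levels form a set of length at most $|b|^{1/5}$.
\end{proposition}

\begin{proof}
Fix $n$. For $k\le n$, let $L_k$ be the supremum, over horizontal curves in $B_k$, of the measure of the set of $x$ whose orbits never enter level $n$. Then $L_n=0$.

Let $k<n$ and $u=|J_k|^{1/4}$. By Lemma \ref{entry}, the points entering the hole with $|X_T|<u$ have measure at most $2uK_k$. On each of the two parts of $W$ where $|X_T|\ge u$, the arrival lies in $B_{k+1}$ by Lemma \ref{arr}. There $|dX^+/dX_T|\ge u$, by \eqref{1d} and Lemma \ref{ren}\,(2). So the arrivals form an arc of slope at most $1/u\le|J_{k+1}|^{-1/4}$, which extends to a horizontal curve of level $k+1$. Hence
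$$L_k\le2uK_k+2K_kL_{k+1}/u\le2|J_k|^{0.24}+2|J_k|^{-0.26}L_{k+1}.$$
Since $|J_{k+1}|=|J_k|^{m_k}$, downward induction gives $L_k\le|J_k|^{1/5}$. Now let $n\to\infty$.
\end{proof}

The hypothesis on $K_k$ is automatic at levels of type I, by \eqref{small}.

\section{Growth of open sets along a tail}\label{s.growth}

The \emph{extent} of an arc is the length of its projection to the $x$-axis. Put $r=10^{-3}$ and $r_0=10^{-8}$. We may assume that $\delta$ is small in terms of $r_0$.

\begin{lemma}[Growth Lemma]\label{growth}
Consider the parameter given by a word with a tail from level $j$. Every non-empty open set $O\subset B_j$ contains a compact arc some iterate of which, in the coordinates of some level $k\ge j$, lies in $\Int B_k$ and has extent greater than $r_0/2$.
\end{lemma}

We use the following form of Rouch\'e's theorem. Let $h:\Omega\to D$ be a proper holomorphic map of degree $N$ onto a disc, and let $V\Subset D$ be a domain. Let $\varphi$ be holomorphic near $\overline V$, with $|\varphi-w|\ge r_1+r_2$ on $\partial V$. Let $\psi$ be holomorphic near $h^{-1}(\overline V)$, with $|\psi-\varphi\circ h|<r_2$. Then $\psi$ maps each component of $h^{-1}(V)\cap\{|\psi-w|<r_1\}$ properly onto $\D(w,r_1)$. The degree is at most $N$ times the number of zeros of $\varphi-w$ in $V$.

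\begin{proof}[Proof of Lemma \ref{growth}]
At a tame level, an open dense set of points makes its first entry into the hole at an interior point, by Lemma \ref{entry}. These points arrive in the interior of the next box, by Lemma \ref{arr}. By Baire's theorem there is $(s_0,y_0)\in O$ for which this happens at every level $k\ge j$. Let $x^{(k)}$ be the first coordinate of its arrival in $B_k$, with $x^{(j)}=s_0$.

We construct nested simply connected domains $\Omega_k\ni s_0$ in $\mathbb C$ with the following property. For $s\in\Omega_k$, the corresponding iterate of $(s,y_0)$ has coordinates of level $k$ in $\D(x^{(k)},r_0)\times\D(3)$. Moreover its first coordinate
$$h_k:\Omega_k\to\D(x^{(k)},r_0)$$
is proper of degree at most $2^{k-j}$. Start with $\Omega_j=\D(s_0,r_0)$.

Given $\Omega_k$, let $\Omega_k'$ be the component of $h_k^{-1}(\D(x^{(k)},r\ell))$ containing $s_0$. Follow the real orbit $(x_t)$ at level $k$ up to its first entry $T$ into the hole. We show that at each visit to $U$, the first coordinate maps a smaller neighborhood of $s_0$ properly onto $\D(x_t,r\ell)$, with no increase of the degree.

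Let $t<t+n\le T$ be consecutive visits, and put $u=|x_t-\omega|\ge\ell$. The relevant inverse branch of $p^n$ is $q_\pm\circ Q_n$, where $Q_1$ is the identity. By Lemma \ref{exp}, $|Q_n'|\le1.5u$ near $x_{t+n}$. So $Q_n$ maps $\D(x_{t+n},100r\ell)$ into $\D(p(x_t),200ru^2)$, and this disc does not contain $v$. The inverse branch is therefore univalent on $\D(x_{t+n},100r\ell)$.

By Koebe's distortion theorem and Lemma \ref{exp}, it maps $\D(x_{t+n},1.02r\ell)$ onto a domain $V\Subset\D(x_t,r\ell)$. On $V$, the first coordinate of $F^n$ differs from $\varphi=p^n$ by $O(|J|^{0.9})$. Rouch\'e's theorem gives the required step. The piece of orbit before the first visit to $U$ is treated in the same way, using only the contracting branches $q_\pm$.

At time $T$ we thus have a proper map onto the disc $\D(X_T,r)$ in the variable $X$. Let $V$ be the concentric disc of radius $r/4$ or $r/2$, chosen so that $-X_T$ is at distance at least $r/8$ from $\partial V$. Then $|X^2-X_T^2|\ge r^2/32>3r_0$ on $\partial V$, while $|X^+-X^2-\tilde c|\le2\delta$. Rouch\'e's theorem with $\varphi(X)=X^2+\tilde c$ gives $\Omega_{k+1}\subset\Omega_k'$, and the degree at most doubles. All these domains are simply connected by the maximum principle.

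Since $h_k$ has degree at most $2^{k-j}$, the annulus $\Omega_k\setminus\overline{\Omega_k'}$ has modulus at least
$$\frac{1}{2\pi\,2^{k-j}}\log\frac{r_0}{r\ell_k}.$$
Along a tail, $\log(1/\ell_k)\asymp m_k\ge2^{k-j}m_j$. So the moduli have infinite sum, and the diameter of $\Omega_k$ tends to zero by Gr\"otzsch's inequality.

Hence, for large $k$, a horizontal segment in $O$ through $(s_0,y_0)$ leaves $\Omega_k$. Its component in $\Omega_k$ containing $s_0$ is mapped by $h_k$ onto a real interval of length at least $r_0$. The corresponding states lie in $\Int B_k$ by Lemma \ref{arr}. A compact subarc has the required properties.
\end{proof}

\begin{lemma}\label{prop}
Suppose level $k$ is tame. Every arc in $B_k$ of extent at least $r_0/2$ has a subarc which arrives in $B_{k+1}$ with $x$-projection containing $[\tilde v+0.01,\tilde v+0.9]$.
\end{lemma}

\begin{proof}
Under $x^2-2$, every subinterval of $[-2,2]$ of length $r_0/4$ covers $[-2,2]$ within a bounded time. Since $\delta$ is small, the $x$-projection of some iterate of the arc contains $[-1,1]$. Apply Lemmas \ref{ren}\,(2) and \ref{arr} to a subarc along which $X$ runs from $0$ to $1$.
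\end{proof}

\section{Sinks at a level of type II}\label{s.sink}

\subsection{Creation of a sink}

\begin{lemma}[Sink Lemma]\label{sink}
Consider a word with $m_1$ even that ends with a tail, defined for $b$ in an interval $\mathcal I\not\ni0$. For $m$ large, and then $k$ large, one can keep the levels below $k$, take level $k$ of type II and period $m$, and continue from level $k+1$ with a tail, in such a way that the following holds.

There is a parameter on the curve of the new word, with $b\in\mathcal I$, such that at all nearby parameters level $k-1$ is tame, Lemma \ref{entry} holds with $K_k\le|J_k|^{-1/100}$, and $F=F_k$ has a closed set $S\subset B_k$ with these properties.
\begin{enumerate}[\rm(1)]
\item $S$ is attracted to a sink whose orbit does not meet $\Phi_k(B_{k+1})$.
\item Every arc in $B_k$ whose $x$-projection contains $[-1.85,-1.75]$ meets $S$.
\item The maximal invariant set $\Lambda$ of $B_k\setminus(\Int S\cup\Int\Phi_k(B_{k+1}))$ has a dominated splitting. Its dominating direction has slope at most $|J_k|^{-0.6}$ wherever $|y-\omega|>|J_k|^{0.3}$.
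\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: choice of the periods.}
Shrinking $\mathcal I$, we may assume that it is compact and its endpoints satisfy $|b_0|=|b_1|^{1+\nu}$ with $0<\nu<0.01$. Level $k+1$ will be of type I with large period. By Lemma \ref{ren}\,(1) we can therefore fix $m\ge600$ so large that $|\log\tilde\sigma/\log4-1|<\nu/10$. From now on constants may depend on $m$, and $k$ is large.

Since $m_{k-1}$ is large, $F$ is as close to the quadratic family as we like, and level $k-1$ is tame. Since $P_k$ is even, the coupling of $F$ is $J=-\varepsilon$, where $\varepsilon=|b|^{P_k}$. Put $\varepsilon_1=|b_1|^{P_k}$. As $b$ runs over $\mathcal I$, $\varepsilon$ runs over $[\varepsilon_1^{1+\nu},\varepsilon_1]$. Give level $k+1$ the period
$$n=\bigl\lfloor(1+\nu/2)\log(1/\varepsilon_1)/\log4\bigr\rfloor .$$
Then $|J_{k+1}|\le\varepsilon_1^m\le10^{-300n}$, so the word can be continued with a tail. The bound on $K_k$ holds for large $k$. By \eqref{Qn}, along the curve of the new word,
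\begin{equation}\label{scale}
\tilde d=\tilde v-\tilde\beta^-\asymp\tilde\sigma^{-n},\qquad \varepsilon_1^{1+3\nu/4}\le\tilde\sigma^{-n}\le\varepsilon_1^{1+\nu/4}.
\end{equation}

\smallskip
\emph{Step 2: the second critical point.}
An orbit in $B$ can come close to $\omega$ at time $0$ in two ways. Either $x_{-1}\approx-1.376$, as the orbits of $\Phi(B_{k+1})$ do, or $x_{-1}\approx1.376$. In the second case $x_{-2}\approx\pm1.808$, and \emph{only the negative value lies in $I$}.

Near $x_{-2}=-1.808$ we use $(s,w)=(x_0,x_{-3})$ as coordinates for the state $(x_{-2},x_{-3})$. Differentiating $x_{t+1}=g(x_t,x_{t-1})$ at fixed $s$ gives $\partial_wx_{-2}=O(\varepsilon)$ and $\partial_wx_{-1}=O(\varepsilon^2)$. Hence
\begin{equation}\label{dw}
\partial_wx_t=O(\varepsilon^3)\qquad(t=1,2,3).
\end{equation}
The function $x_2(s,0)=p^2(s)+O(\varepsilon)$ has a non-degenerate critical point $s^*=\omega+O(\varepsilon)$. By Cauchy's inequality, near $s^*$,
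\begin{equation}\label{ds}
|\partial_sx_2(s,0)|\asymp|s-s^*|,\quad \partial_s\partial_wx_2=O(\varepsilon^3),\quad \partial_sx_1=O(|s-s^*|+\varepsilon).
\end{equation}
Put
$$S=\{|s-s^*|\le\varepsilon^{1.4},\ |w|\le3\}.$$
At $x_{-2}=-1.85$ and $-1.75$, the value of $s$ is close to $0.45$ and $-0.52$ respectively. This gives (2).

On $S$, the state $(x_3,x_2)$ has derivative $O(\varepsilon^{1.4})$ in $s$ and $O(\varepsilon^3)$ in $w$. So $F^5(S)$ has diameter $O(\varepsilon^{2.8})$.

At the point $(s^*,0)$ we have $X=O(\varepsilon)$, so $G(X,0)=\tilde v+O(\varepsilon^2)$. Its $x_{-1}$ exceeds the value that defines $G$ by about $2.75$, and $J<0$. By Lemma \ref{ren}\,(2), its arrival satisfies
\begin{equation}\label{offset}
\tilde v-X^+\asymp\varepsilon .
\end{equation}

\smallskip
\emph{Step 3: closing the orbit.}
Consider first the map $x^2+c_0$ from the proof of Lemma \ref{sum}. It has the orbits
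$$\pm0.291\mapsto-1.808\mapsto1.376\mapsto0,$$
up to rounding. Take the initial point with $X>0$, and pull it back repeatedly by the inverse branch $q_\pm\circ Q_m$ of $p^m$ that takes values in $\{X>0\}$. For large $X$ this branch sends $X$ to a value $\asymp\sqrt X$, and for bounded $X$ it is described by \eqref{1d}. So the preimages decrease to $\tilde\beta$. Fix one of them, $X_*\in(\tilde\beta,2.5)$. Its finite orbit to $0$ depends only on $m$, and it is non-critical before the last point.

Return to $F$. By the implicit function theorem, the states $\Phi(X,Y)$ that follow this finite orbit and end with $x=s^*$ form a graph $X=\chi(Y)$, $|Y|\le3$, which is $C^1$-close to $X=X_*$. Pull this graph back by $F_{k+1}$, first $n$ times along the branch near $\tilde\beta$ and then once along the branch near $\tilde\beta^-$. We obtain a graph $X=\chi_n(Y)$ depending continuously on $b$. Since $|J_{k+1}|$ is much smaller than $\tilde\sigma^{-n}$, it satisfies $\tilde\beta^--\chi_n\asymp\tilde\sigma^{-n}$.

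For the arrival $(X^+,X)$ of $(s^*,0)$, write
$$X^+-\chi_n(X)=\tilde d+(\tilde\beta^--\chi_n(X))-(\tilde v-X^+).$$
By \eqref{scale} and \eqref{offset}, this is positive at $b_0$ and negative at $b_1$. Choose $b$ where it vanishes. Then the orbit of $(s^*,0)$ has $x_N=s^*$ for some $N$, with $x_{N-2}\approx-1.808$ and $x_{N-3}\approx\pm0.291$.

Apart from a bounded number of steps, this orbit consists of $n$ iterates of $F_{k+1}$ near its fixed point, where the derivative has maximum norm at most $4.1$. So the derivatives from time $3$ up to time $N$ are $O(4.1^n)$, hence at most $\varepsilon^{-1.1}$. By induction on time, the orbit of $F^5(S)$ stays within $O(\varepsilon^{1.7})$ of that of $(s^*,0)$, and the same derivative bound holds along it.

Therefore the return map $(s,w)\mapsto(x_N,x_{N-3})$ sends $S$ into its interior, and it has derivative $O(\varepsilon^{0.3})$. So $S$ is attracted to a sink, and this is an open condition on the parameters. The sink passes the hole with $x_{-1}>0$, so it does not meet $\Phi(B_{k+1})$. This proves (1).

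\smallskip
\emph{Step 4: domination.}
Consider a full orbit in $\Lambda$ and the cone of slopes at most $\varepsilon^{-0.6}$. If $|x_t-\omega|>\varepsilon^{0.3}$, then $dx_{t+1}/dx_t=p'(x_t)+O(\varepsilon^{0.4})$ on the cone. So the cone is mapped to slopes $O(\varepsilon^{-0.3})$.

Now let $|x_0-\omega|\le\varepsilon^{0.3}$. If $x_{-1}<0$, then $x_{-1}=q_-(x_0)+O(\varepsilon)$, and Lemma \ref{ren}\,(2) gives $X^+\ge\tilde v-O(\varepsilon^2)$. Since $\varepsilon^2$ is much smaller than $\tilde d$, the arrival lies in $\Int B_{k+1}$. This is excluded.

So $x_{-1}>0$, and by Step 2 the state at time $-2$ has coordinates $(s,w)$ with $|s-s^*|\ge\varepsilon^{1.4}$. A vector in the cone at time $-2$ satisfies $|dw|=O(\varepsilon^{-0.6})|ds|$. By \eqref{dw} and \eqref{ds}, its slope at time $2$ is
$$\left|\frac{dx_1}{dx_2}\right|=O\left(\frac{|s-s^*|+\varepsilon}{|s-s^*|}\right)=O(\varepsilon^{-0.4}).$$
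The next approach to $\omega$ does not occur before time $4$. Thus every orbit in $\Lambda$ splits into pieces of length $1$ or $4$, each of which maps the cone well inside itself. This gives a dominated splitting. Its dominating direction lies in the cone, except possibly one step after an approach to $\omega$. This proves (3).
\end{proof}

\subsection{Density of the captured points}
We use a theorem of Pujals and Sambarino \cite[Theorem B]{PS00}. Let a $C^2$ diffeomorphism of a compact surface have a compact invariant subset of its non-wandering set, with a dominated splitting, in which all periodic points are hyperbolic saddles. Then this subset is the union of a hyperbolic set and finitely many periodic simple closed curves.

The theorem applies to $F_k$, since $F_k$ is conjugate on $B_k$ to an iterate of $H$, and $H|_{B_1}$ extends to a diffeomorphism of the sphere. Periodic closed curves cannot occur, because $H$ contracts area.

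\begin{lemma}\label{dense}
Suppose that the conclusions of Lemma \ref{sink} hold at level $k$, and that all periodic points of $H$ are hyperbolic. Then the points that converge to a sink or enter $\Int\Phi_k(B_{k+1})$ form a dense subset of $B_k$.
\end{lemma}

\begin{proof}
Suppose that a non-empty open set $V$ contains no such point. Its orbits avoid $S$. So their $\omega$-limit sets lie in the set $\Lambda'$ of non-wandering points of $\Lambda$ that are not sinks. Sinks are isolated in the non-wandering set, so $\Lambda'$ is compact. By the theorem above, it is hyperbolic.

By Baire's theorem, all late iterates of some open subset of $V$ lie in a small neighborhood of $\Lambda'$. Take a short arc in one of these iterates, tangent to a thin unstable cone. The lengths of its iterates tend to infinity.

Suppose that all its iterates had extent less than $0.01$. Then infinitely many of them would lie in $\{|y-\omega|>0.1\}$. By Lemma \ref{sink}\,(3) these would be graphs of bounded slope, hence of bounded length, which is impossible. So some iterate has extent at least $0.01$.

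By the uniform expansion in Lemma \ref{sum}, within a time depending only on $m$ the arc meets $\{|X|\le0.6\}$, with extent bounded below in terms of $m$. It then contains a point with $|J|^{1/4}\le|X|\le1$. By Lemma \ref{arr}, this point enters $\Int\Phi_k(B_{k+1})$, a contradiction.
\end{proof}

\section{Detection of wild attractors}\label{s.proof}

\subsection{The Cantor set}

\begin{lemma}\label{cantor}
At the parameter given by an infinite word, $H$ has an invariant Cantor set $A\subset B_1$ on which it is conjugate to an adding machine. Every orbit that enters all levels converges to $A$.
\end{lemma}

\begin{proof}
The sets $F_k^t(\Phi_k(B_{k+1}))$, $0\le t<m_k$, lie in $B_k$ and are permuted cyclically. They are pairwise disjoint, because $F_k$ is injective and $y$ is close to $\omega$ only for $t=0$. So the $P_{k+1}$ sets
$$(F_1^{t_1}\Phi_1)\circ\dots\circ(F_k^{t_k}\Phi_k)(B_{k+1}),\qquad0\le t_i<m_i,$$
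are disjoint, and $H$ maps each one into the next in a cyclic order. By Lemma \ref{ren}\,(3) and Cauchy's inequality, each map $F_i^{t}\Phi_i$ is $\frac12$-Lipschitz on $[-3,3]^2$. So the diameters of these sets tend to zero. Let $A$ be the intersection over $k$ of their unions.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We need one more observation. Fix $b$ with $0<|b|<1$. Then \emph{only countably many $c$ give a map $H$ with a non-hyperbolic periodic point}. Indeed, such a point has a multiplier $\pm1$. For each period, the set of $c\in\mathbb C$ where this happens is constructible. It is also bounded, because for large $|c|$ all coordinates of periodic points have modulus close to $\sqrt{|c|}$, and so these points are saddles. Hence it is finite.

\begin{proof}[Proof of Theorem \ref{main}]
Take level $1$ of type I, with $m_1$ even and so large that $|c+2|<\eta$ in its window. Put $b_\eta=\min\{10^{-300m_1},\eta^5\}$. Let $\mathcal I_0$ be a compact non-degenerate subinterval of the given interval, with $0\notin\mathcal I_0$. Let $O_1,O_2,\dots$ be a basis of non-empty open subsets of $(-1.5,1.5)\times(-3,3)\subset B_1$.

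We construct finite words, each extending the previous one, and nested compact non-degenerate intervals $\mathcal I_i$. Let $\mathcal W_i$ be the compact set of parameters $(c,b)$ with $b\in\mathcal I_i$ and with $\tilde c\in[-2.5,-1.5]$ at the last level of the $i$-th word. We require the following on $\mathcal W_i$.
\begin{enumerate}[(i)]
\item The last level is of type I and satisfies $|J|\le10^{-300m}$. The other levels of type I are tame.
\item There are $i$ levels of type II, and each satisfies the conclusions of Lemma \ref{sink}.
\item Each of $O_1,\dots,O_i$ meets the basin of a sink.
\end{enumerate}
The word consisting of level $1$ alone satisfies these conditions for $i=0$.

Suppose they hold for $i$. Fix $b\in\Int\mathcal I_i$. The word can be continued by uncountably many tails, and these give distinct values of $c$. So we can choose a tail whose parameter $\pi=(c,b)$ has only hyperbolic periodic points.

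At $\pi$, follow $O_{i+1}$ down the levels. Use Lemmas \ref{entry} and \ref{arr} at levels of type I, and Lemma \ref{dense} at levels of type II. Either $O_{i+1}$ meets the basin of a sink, or an open subset of it enters the first level of the tail. In the second case, Lemma \ref{growth} gives a compact arc in $O_{i+1}$ with an iterate of extent greater than $r_0/2$ in $\Int B_j$, for some level $j$ of the tail.

Either alternative persists in a neighborhood $\mathcal N$ of $\pi$. Choose an interval $\mathcal I\subset\mathcal I_i$ around $b$, and a truncation of the word beyond level $j$, whose window over $\mathcal I$ lies in $\mathcal N$. Apply Lemma \ref{sink} with $k$ beyond this truncation. It gives a new word and a parameter $\pi'\in\mathcal N$, and we may take its $b$ in $\Int\mathcal I$.

At $\pi'$, the set $O_{i+1}$ meets the basin of a sink. This is clear in the first alternative. In the second, apply Lemma \ref{prop} at the tame levels $j,\dots,k-1$. A subarc arrives in $B_k$ with $x$-projection containing $[v_k+0.01,v_k+0.9]$, where $v_k\approx-1.893$. By Lemma \ref{sink}\,(1) and (2), it meets the basin of the new sink.

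This property and the conclusions of Lemma \ref{sink} hold in a neighborhood of $\pi'$. A long enough truncation of the new word and a short enough interval $\mathcal I_{i+1}$ therefore satisfy (i)--(iii) for $i+1$.

Now take the parameter in $\bigcap_i\mathcal W_i$, and let $A$ be the Cantor set of Lemma \ref{cantor}. By Proposition \ref{measure}, the complement of the basin of $A$ meets every horizontal line of $B_1$ in a set of length at most $|b|^{1/5}<\eta$. These lines have length greater than $1$, so (1) holds with $B=B_1$.

Each level $k$ of type II carries a sink that enters level $k$ but not level $k+1$. So there are infinitely many sinks. By (iii), the union of the basins of all sinks is dense in $(-1.5,1.5)\times(-3,3)$. Every orbit in $B_1$ visits this open set, by Lemma \ref{exp}. So the union is dense in $B_1$, and (2) holds.

Finally, the basin of $A$ is contained in the open set $\bigcup_{n\ge0}H^{-n}(\Int B_1)$. The basins of the sinks form an open dense subset of that set, and they are disjoint from the basin of $A$. Hence the basin of $A$ is nowhere dense. The linear conjugacy transfers all these statements to $f_{a,b}$.
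\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\mu$ be the unique invariant probability measure on $A$. It has no atoms. The time averages of every orbit converging to $A$ converge to $\mu$, so $\mu$ is physical. Conversely, an orbit whose time averages converge to $\mu$ enters $\Int B$ and is not attracted to a sink. As above, such points form a nowhere dense set.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AYYK92} J. C. Alexander, J. A. Yorke, Z. You and I. Kan, Riddled basins, Internat. J. Bifur. Chaos 2 (1992), 795--813.

\bibitem{BMP} M. Benedicks, M. Martens and L. Palmisano, Newhouse laminations, arXiv:1811.00617.

\bibitem{B18} P. Berger, Zoology in the H\'enon family: twin babies and Milnor's swallows, arXiv:1801.05628.

\bibitem{BB23} P. Berger and S. Biebler, Emergence of wandering stable components, J. Amer. Math. Soc. 36 (2023), 397--482.

\bibitem{BKNS96} H. Bruin, G. Keller, T. Nowicki and S. van Strien, Wild Cantor attractors exist, Ann. of Math. 143 (1996), 97--130.

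\bibitem{CLM05} A. de Carvalho, M. Lyubich and M. Martens, Renormalization in the H\'enon family, I: universality but non-rigidity, J. Stat. Phys. 121 (2005), 611--669.

\bibitem{CV01} E. Colli and E. Vargas, Non-trivial wandering domains and homoclinic bifurcations, Ergodic Theory Dynam. Systems 21 (2001), 1657--1681.

\bibitem{DH85} A. Douady and J. H. Hubbard, On the dynamics of polynomial-like mappings, Ann. Sci. \'Ecole Norm. Sup. 18 (1985), 287--343.

\bibitem{GvST89} J.-M. Gambaudo, S. van Strien and C. Tresser, H\'enon-like maps with strange attractors: there exist $C^\infty$ Kupka--Smale diffeomorphisms on $S^2$ with neither sinks nor sources, Nonlinearity 2 (1989), 287--304.

\bibitem{GGS22} P. Guarino, P.-A. Guih\'eneuf and B. Santiago, Dirac physical measures on saddle-type fixed points, arXiv:1909.02172.

\bibitem{G79} J. Guckenheimer, Sensitive dependence to initial conditions for one dimensional maps, Comm. Math. Phys. 70 (1979), 133--160.

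\bibitem{KS17} S. Kiriki and T. Soma, Takens' last problem and existence of non-trivial wandering domains, Adv. Math. 306 (2017), 524--588.

\bibitem{L94} M. Lyubich, Combinatorics, geometry and attractors of quasi-quadratic maps, Ann. of Math. 140 (1994), 347--404.

\bibitem{LM11} M. Lyubich and M. Martens, Renormalization in the H\'enon family, II: the heteroclinic web, Invent. Math. 186 (2011), 115--189.

\bibitem{M85} J. Milnor, On the concept of attractor, Comm. Math. Phys. 99 (1985), 177--195.

\bibitem{Mi81} M. Misiurewicz, Absolutely continuous measures for certain maps of an interval, Publ. Math. IH\'ES 53 (1981), 17--51.

\bibitem{N79} S. Newhouse, The abundance of wild hyperbolic sets and non-smooth stable sets for diffeomorphisms, Publ. Math. IH\'ES 50 (1979), 101--151.

\bibitem{Ou20} D.-S. Ou, Nonexistence of wandering domains for strongly dissipative infinitely renormalizable H\'enon maps at the boundary of chaos, Invent. Math. 219 (2020), 219--280.

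\bibitem{PT93} J. Palis and F. Takens, Hyperbolicity and sensitive chaotic dynamics at homoclinic bifurcations, Cambridge University Press, 1993.

\bibitem{PS00} E. R. Pujals and M. Sambarino, Homoclinic tangencies and hyperbolicity for surface diffeomorphisms, Ann. of Math. 151 (2000), 961--1023.

\bibitem{vS10} S. van Strien, One-dimensional dynamics in the new millennium, Discrete Contin. Dyn. Syst. 27 (2010), 557--588.

\end{thebibliography}

\end{document}
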